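\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Ch}{\mathcal C}
\newcommand{\oK}{\overline K}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\length}{length}

\title[Asymptotic topology of moduli of sheaves on threefolds]{Asymptotic topology of moduli spaces of sheaves on threefolds: an Atiyah--Jones theorem}
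\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rational homology of the moduli spaces of slope-stable sheaves on a smooth complex projective threefold $X$, in any rank, in the limit of large Chern classes. As $c_3\to-\infty$, the cohomology becomes the tensor product of a free tautological algebra with the cohomology of an Uhlenbeck space. The direct limit of the homology of these Uhlenbeck spaces as $c_2\to\infty$ is the homology of the group of algebraic $1$-cycles on $X$. The double limit is therefore independent of rank and polarization, and is given by the Lawson homology and the Griffiths group of $X$. We deduce that the rational, direct limit form of the Atiyah--Jones conjecture holds on every rationally connected threefold, in particular on $\PP^3$, and fails on every Calabi--Yau threefold.
\end{abstract}

\maketitle
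\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A principal reason for studying Bridgeland stability on a threefold is to learn about its moduli spaces of sheaves. For threefolds of Picard rank $1$ satisfying the generalized Bogomolov--Gieseker inequality, Jardim and Maciocia \cite{JM} identified the Gieseker stable sheaves with the objects that are asymptotically stable along suitable paths, with the aim of rebuilding the Gieseker moduli space by wall-crossing. Stability conditions and such a comparison are now available on all smooth projective varieties \cite{Li26,Xu}. Still, the moduli spaces themselves are understood mainly for small or extremal Chern classes, see for instance \cite{AJO}. In general they are singular and have many components \cite{JMT}.

For surfaces, large Chern classes make the topology simpler. Atiyah and Jones \cite{AJ} predicted that instanton moduli spaces approximate a space of continuous maps as $c_2$ grows. Taubes \cite{Tau} proved this for the direct limit of the moduli spaces on any closed oriented $4$-manifold, and Boyer, Hurtubise, Mann and Milgram \cite{BHMM} obtained a stable range on the sphere. For sheaves on algebraic surfaces, see \cite{Got,JLi,CW}. These arguments depend on the moduli spaces being smooth, or having the expected dimension. For the singular Hilbert and Quot schemes of points, cohomology is computed in \cite{HJNTY,AGMMR} by letting the dimension of the ambient space tend to infinity.

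The goal of this paper is to find and prove the analogue of Taubes' theorem on threefolds. Let $X$ be any smooth connected complex projective threefold, with a very ample line bundle $\OO(1)$. Fix $r\ge1$ and a line bundle $L$. For $\beta\in H^4(X,\Z)$, let
\[
M_{\beta,N}=\{\,\mu\text{-stable torsion-free }E \mid \operatorname{rk}E=r,\ \det E\simeq L,\ c_2(E)=\beta,\ \chi(E)=-N\,\}.
\]
When $r$ and $\deg L$ are coprime, this is the whole Gieseker moduli space. From now on, (co)homology has rational coefficients.

There is a universal sheaf $\mathcal E$ with determinant $L$ on a $\mu_r$-gerbe over $M_{\beta,N}$, and the gerbe has the same rational cohomology as $M_{\beta,N}$. For $\alpha\in H^a(X)$, the \emph{tautological class} $\tau_j(\alpha)$ is the component of degree $2j+a-6$ of
\[
-\int_X\ch(\mathcal E)\td(X)\,\alpha .
\]
Let $\Theta$ be the free graded-commutative algebra on the symbols $\tau_j(\alpha)$, linear in $\alpha$, which have $j\ge2$ and positive degree. It is the cohomology of a component of the space of continuous maps $X\to BSU$, so it is the limit that Atiyah and Jones would predict. Let $\Lambda\subset\Theta$ be generated by the symbols with $j\ge3$.

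We first let $N\to\infty$. Let $B_\beta$ be the set of pairs $(W,\gamma)$, where $W$ is a $\mu$-stable reflexive sheaf of rank $r$ and determinant $L$, and $\gamma$ is an effective $1$-cycle with $c_2(W)+[\gamma]=\beta$. This is an algebraic Uhlenbeck space; compare with \cite{Tian,GT}. Its topology is given in Section~\ref{sec:uhl}. For $r=1$ it is the Chow variety $\Ch_\beta$ of effective $1$-cycles of class $\beta$. Define $\pi\colon M_{\beta,N}\to B_\beta$ by sending $E$ to $E^{**}$ together with the $1$-cycle of $E^{**}/E$.

\begin{mthm}\label{mt1}
Fix $\beta$ and $c$. For $N\gg0$, pull-back by $\pi$ and the tautological classes give a map
\[
H^*(B_\beta)\otimes\Lambda\longrightarrow H^*(M_{\beta,N})
\]
which is an isomorphism in degrees at most $c$.
\end{mthm}

Adding an effective $1$-cycle $\delta$ defines a continuous map $B_\beta\to B_{\beta+[\delta]}$, so we can now let $c_2$ grow. The result involves the Lawson homology groups $L_1H_k(X)$, which we recall in Section~\ref{sec:AJ}, and the group $\Griff(X)$ of homologically trivial $1$-cycles modulo algebraic equivalence. The following is the central result of the paper.

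\begin{mthm}\label{mt2}
Let $W_0$ be any $\mu$-stable reflexive sheaf of rank $r$ and determinant $L$, and put $\beta_0=c_2(W_0)$. The maps $\gamma\mapsto(W_0,\gamma)$ induce an isomorphism
\[
\varinjlim_\delta H_*(\Ch_{[\delta]})\xrightarrow{\ \sim\ }\varinjlim_\delta H_*(B_{\beta_0+[\delta]}),
\]
where $\delta$ runs over the directed set of effective $1$-cycles. Consequently
\[
\varinjlim_\delta H_*(B_{\beta_0+[\delta]})\simeq \Q[\Griff(X)]\otimes\Sym\Bigl(\bigoplus_{i>0}L_1H_{i+2}(X)_\Q\Bigr),
\]
with $L_1H_{i+2}$ placed in degree $i$ and $\Sym$ taken in the graded sense.
\end{mthm}

Thus the limit depends neither on $r$, nor on $L$, nor on the polarization. To compare it with $\Theta$, let $H^*_{\rm per}(B_\beta)$ be the intersection of the images of all the maps $H^*(B_{\beta+[\delta]})\to H^*(B_\beta)$. In the range of Main Theorem~\ref{mt1}, we call the classes in $H^*_{\rm per}(B_\beta)\otimes\Lambda$ the \emph{persistent} classes of $M_{\beta,N}$.

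\begin{mthm}\label{mt3}
\leavevmode
\begin{enumerate}
\item Suppose that $X$ is rationally connected, for example Fano. Given $c$, there is an effective $1$-cycle $\delta_0$ with the following property. If $\beta=\beta_0+[\delta]$ with $\delta\ge\delta_0$, and $N\gg0$, then in degrees at most $c$ the map $\Theta\to H^*(M_{\beta,N})$ is an isomorphism onto the persistent classes.
\item If $H^{3,0}(X)\ne0$, then $\Theta\to H^*(M_{\beta,N})$ has a kernel in degree $1$ for all $\beta$ and $N$.
\end{enumerate}
\end{mthm}

The direct limit in $c_2$ cannot in general be replaced by a stable range: on a very general quintic threefold, even the number of connected components is unbounded (Section~\ref{sec:ex}). We do not know whether there is a stable range in $c_2$ on $\PP^3$, and we do not make the bounds on $N$ effective.

The proofs do not cross Bridgeland walls, but they use the same elementary operation, namely varying a sheaf while a subsheaf and the quotient stay fixed. Inside a Quot scheme these variations form affine spaces, however singular the scheme is. In Section~\ref{sec:van} we use them to show that sheaves with a bounded number of generators at a given point contribute nothing to cohomology in low degree. Section~\ref{sec:fib} computes the cohomology of the fibres of $\pi$, and Main Theorem~\ref{mt1} follows in Section~\ref{sec:uhl}. The other two theorems are proved in Section~\ref{sec:AJ}, by a homotopy built from the Serre construction.

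Several ideas are borrowed. The affine spaces are of Bia\l ynicki-Birula type \cite{BB}. Proving stability through compactly supported cohomology goes back to Arnold and to Segal \cite{Seg}. Nested Quot schemes are used as in \cite{EL}. Degeneracy cycles were used to map to cycle groups by Lawson and Michelsohn \cite{LM}, and our homotopy plays the role of Taubes' gluing.

\section{Background material and notation}\label{sec:back}

Varieties are reduced, separated and of finite type over $\C$, and may be reducible. Parameter spaces carry their reduced structure. We use sheaf cohomology in the classical topology, and $H_i$ denotes the dual of $H^i$. A map is a \emph{$c$-equivalence} if it induces isomorphisms on $H^i$ for $i\le c$.

For a coherent sheaf $V$ and an effective $1$-cycle $\gamma$, let $Y(V;\gamma,\chi)$ be the projective variety of subsheaves $K\subset V$ such that $T=V/K$ has dimension at most $1$, fundamental $1$-cycle $\gamma$ and Euler characteristic $\chi$. The \emph{torsion} of $T$ means its maximal subsheaf of finite length. We write it as $\oK/K$.

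Up to the end of Section~\ref{sec:fib}, the letter $W$ denotes a non-zero reflexive sheaf from a fixed bounded family, and $1$-cycles have degree at most a fixed integer $d$. A number is \emph{bounded} if it has a bound depending only on this family, on $d$ and on the integers fixed in the statement at hand. The thresholds in ``$k\gg0$'' and ``$\chi\gg0$'' are bounded in this sense. We freely use that integral curves of bounded degree form a bounded family, and that boundedness of families of sheaves is preserved by tensor products, kernels, images and cokernels \cite{Gro}.

\subsection{Null varieties}

\begin{definition}
A variety $S$ is \emph{$c$-null} if $H^i_{\rm c}(S)=0$ for all $i\le c$.
\end{definition}

The next lemma follows from the long exact sequence, the Leray spectral sequence, the K\"unneth formula and Artin vanishing.

\begin{lemma}\label{null}
\leavevmode
\begin{enumerate}
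\item If the level sets of an integer-valued semicontinuous function on $S$ are $c$-null, or the fibres of a morphism from $S$ are $c$-null, then $S$ is $c$-null.
\item If $S$ is $c$-null, so are its products with other varieties and the vector bundles over it.
\item A smooth affine variety of pure dimension greater than $c$ is $c$-null. So is a locally closed subset of a vector space which is invariant under translation by a subspace of dimension greater than $c$.
\item If $Y$ is projective, $Y'\subset Y$ is closed and $Y\setminus Y'$ is $(c+1)$-null, then $Y'\to Y$ is a $c$-equivalence.
\end{enumerate}
\end{lemma}

For a point $y\in X$, we put
\[
g_y(K)=\dim K/\mm_yK,\qquad (K:\mm_y)=\{u\in V\mid \mm_yu\subset K\},\qquad s_y(K)=\dim\,(K:\mm_y)/K.
\]

\begin{lemma}\label{level}
Let $D\subset V$ be a subsheaf. A locally closed subset $S\subset Y(V;\gamma,\chi)$ is $c$-null if all its level sets for one of the following maps are $c$-null:
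\[
K\mapsto K+D,\quad K\mapsto K\cap D,\quad K\mapsto\oK,\quad K\mapsto\text{the $0$-cycle of }\oK/K,\quad K\mapsto(K:\mm_y).
\]
\end{lemma}

\begin{proof}
For the first two maps, stratify $S$ by the Hilbert polynomial of $V/(K+D)$. For the next two, use the length of $\oK/K$, which equals $h^0(T(-m))$ for large $m$. For the last one, use $s_y$. These invariants are semicontinuous. On each reduced stratum the sheaves in question form flat families, so the map is a morphism to a Quot scheme or to a symmetric product. Now apply Lemma~\ref{null}(1).
\end{proof}

We will also use the following remark. Let $p\colon\PP(\mathcal F)\to S$ be the projectivization of a coherent sheaf, and let $S_j\subset S$ be the closed set where the fibre of $p$ has dimension at least $j$. By proper base change,
\begin{equation}\label{proj}
R^{2j+1}p_*\Q=0,\qquad R^{2j}p_*\Q=\Q_{S_j},
\end{equation}
the latter sheaf being generated by the $j$th power of the hyperplane class.

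\subsection{Cells}

Fix $D\subset V$. The \emph{$D$-cell} of $K$ is the set of subsheaves $K_1\subset V$ with $K_1+D=K+D$ and $K_1\cap D=K\cap D$. It is the affine space
\begin{equation}\label{cell}
\Hom\bigl(K/(K\cap D),\ D/(K\cap D)\bigr).
\end{equation}
Explicitly, let $\psi\colon K+D\to D/(K\cap D)$ be the natural map with kernel $K$, and view an element $\varphi$ of \eqref{cell} as a map on $K+D$ vanishing on $D$. The corresponding subsheaf is $K_\varphi=\ker(\psi-\varphi)$. By Lemma~\ref{level}, a locally closed set is $c$-null if its intersections with all $D$-cells are.

\begin{definition}
Let $a\ge2$. The \emph{$a$-invariants} of $K\subset V$ at $y$ are the numbers $\hom(K,A)$ and $\hom(A,V/K)$, for all coherent sheaves $A$ killed by $\mm_y^a$, together with $g_y\bigl((K:\mm_y)\bigr)$. A locally closed set of subsheaves is \emph{$a$-local} at a finite set $\Sigma\subset X$ if membership in it depends only on the $a$-invariants at the points of $\Sigma$.
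\end{definition}

\begin{lemma}\label{inv}
Suppose that the germ of $\varphi$ at $y$ lies in $\mm_y^a\,\mathcal Hom(K/(K\cap D),D/(K\cap D))$, with $a\ge1$. Then $\hom(K_\varphi,A)=\hom(K,A)$ and $\hom(A,V/K_\varphi)=\hom(A,V/K)$ whenever $\mm_y^aA=0$. If $a\ge2$, then $K_\varphi$ and $K$ have the same $a$-invariants at $y$.
\end{lemma}

\begin{proof}
We work with stalks at $y$. The map $\varphi$ induces zero on $\Ext^i(-,A)$ and on $\Ext^i(A,-)$. Now $K_\varphi$ is the kernel of the surjection $\psi-\varphi$, and $V/K_\varphi$ is the push-out of $0\to K+D\to V\to V/(K+D)\to0$ along $\psi-\varphi$. The long exact sequences give the first claim.

For the second, put $K'=(K:\mm_y)$. Write $\varphi=\sum f_i\varphi_i$, with $f_i\in\mm_y$ and $\varphi_i\in\mm_y\mathcal Hom$. The formula $u\mapsto\sum\varphi_i(f_iu)$ extends $\varphi$ to a map $K'/(K'\cap D)\to D/(K\cap D)$. Let $\varphi'$ be its composition with the projection to $D/(K'\cap D)$. Then $K'_{\varphi'}$ contains $K_\varphi$ with colength $s_y(K)$. Moreover $\mm_yK'_{\varphi'}\subset K_\varphi$, because $\mm_y(K'\cap D)\subset K\cap D$. Since $s_y(K_\varphi)=s_y(K)$, we get $K'_{\varphi'}=(K_\varphi:\mm_y)$. The first claim, applied to $\varphi'$ with $a=1$, gives $g_y(K'_{\varphi'})=g_y(K')$.
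\end{proof}

\section{A vanishing theorem}\label{sec:van}

There are three ways in which $\chi(W/K)$ can be large: the torsion may be long at one point, it may be spread over $X$, or the pure quotient $W/\oK$ may have large Euler characteristic. We treat them in turn. In the first two subsections, $\oK\subset W$ is any subsheaf whose quotient is zero or pure of dimension $1$ and degree at most $d$. These subsheaves do not form a bounded family, and it matters that the thresholds do not depend on them.

\subsection{Torsion at one point}

Let $P_y^k$ be the variety of subsheaves $K\subset\oK$ such that $\oK/K$ has length $k$ and is supported at $y$.

\begin{lemma}\label{punctual}
Fix $a\ge2$ and $c$. For $k\gg0$, the following subsets of $P_y^k$ are $c$-null:
\begin{enumerate}
\item every subset which is $a$-local at $y$ and on which $g_y\le a$;
\item the subsets $\{s_y=s\}$ with $s\le a$.
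\end{enumerate}
\end{lemma}

\begin{proof}
We work with stalks over $(R,\mm)=\OO_{X,y}$. Embed $W$ in a sum of copies of $\OO(m)$ with $m$ bounded, so that $\oK$ lies in a free module $F$. The \emph{order} of a non-zero element or submodule of $F$ is the largest $i$ such that it lies in $\mm^iF$.

The sheaf $\oK$ contains the product of $W$ with at most $d$ ideals of curves of bounded degree. Hence $\oK$ contains an element $u$ of order at most a bounded integer $e$. The number of generators of $\oK$ is bounded as well. Indeed, $W/\oK$ is Cohen--Macaulay, so its Betti numbers are those of its reduction modulo a general $t\in\mm$, which is an $R/t$-module of length at most $d$.

(1) Put $j=a(a+c+1)$. By Lemma~\ref{null}(1), we may fix the order $o$ of $K$. Let $D=\oK\cap\mm^{o+j}F$; the order is constant on $D$-cells.

We claim that $\mm^jD\not\subset K$ for $k\gg0$. Otherwise $\mm^{o+2j}\oK\subset K$, so $o$ tends to infinity with $k$. The module $K/\mm^{2j+e+1}K$ surjects onto the image of $K$ in $F/\mm^{o+2j+e+1}F$. This image contains that of $\mm^{o+2j}u$, which has dimension greater than $o$. Thus $o<a\cdot\length(R/\mm^{2j+e+1})$, a contradiction.

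Write $\ell(A)$ for the least $i$ with $\mm^iA=0$. By the claim, the submodule $A\subset D/(K\cap D)$ of elements killed by $\mm^j$ has $\ell(A)=j$. Present $K/(K\cap D)$ by $a$ generators, with a matrix $\Phi$ whose rows are the relations, and let $I_t$ be the ideal of $t\times t$ minors of $\Phi$, with $I_0=R$. The annihilator of $K/(K\cap D)$ lies in $\mm^j$, since $K$ has an element of order $o$. So $I_a\subset\mm^j$ and $I_aA=0$. Hence there is a $t<a$ with
\[
\ell(I_tA)-\ell(I_{t+1}A)\ge j/a=a+c+1.
\]
Choose a $t\times t$ minor $\Delta$ and an element $w\in\mm^{\ell(I_{t+1}A)}A$ with $\ell(R\Delta w)\ge a+c+1$. Adjoining a column to $\Delta$ and taking cofactors, we get $v\in R^a$ with one entry equal to $\pm\Delta$ and with all entries of $\Phi v$ in $I_{t+1}$. As $I_{t+1}w=0$, the vector $vw$ defines a homomorphism $\varphi\colon K/(K\cap D)\to A$, and $\mm^a\varphi$ has dimension greater than $c$. By Lemma~\ref{inv}, the intersection of our subset with the $D$-cell of $K$ is invariant under translation by $\mm^a\varphi$. So it is $c$-null.

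(2) Put $K'=(K:\mm)$. On the open subset where $g_y(K')\le10a+c$ we have $g_y(K)\le13a+c$, and part (1) applies with $13a+c$ in place of $a$.

On the complement we fix $K'$, by Lemma~\ref{level}. Let $K''=(K':\mm)$ and $D=\mm K''$, so that $\mm K'\subset D\subset K'$. Multiplication embeds $K''/K'$ in $\Hom(\mm/\mm^2,K'/K)$, whence $\dim D/\mm K'\le9a$. Therefore
\[
\dim K/(K\cap D)\ge g_y(K')-10a>c.
\]
If $k>a$, then $K''\ne K'$ and so $D\not\subset K$. Both modules in \eqref{cell} are killed by $\mm$, so the $D$-cell of $K$ has dimension greater than $c$. Every $K_1$ in this cell lies in $K'$ and satisfies $(K_1:\mm)=\{w\in K''\mid\mm w\subset K\cap D\}=K'$. The level set is thus a union of whole cells of dimension greater than $c$.
\end{proof}

\subsection{Torsion away from a finite set}

For $U\subset X$ open, let $Q^k(U)$ be the variety of subsheaves $K\subset\oK$ such that $\oK/K$ has length $k$ and is supported in $U$.

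\begin{lemma}\label{floating}
Fix $c$. For $k\gg0$, the variety $Q^k(U)$ is $c$-null whenever $X\setminus U$ is finite and non-empty.
\end{lemma}

\begin{proof}
We use induction on $c$, the case $c=-1$ being empty. Since $H^0_{\rm c}(U)=0$, the induction hypothesis shows that $Q^{k-1}(U)\times U$ and $Q^k(U)\times U$ are $c$-null. Consider their closed subsets
\[
G_j=\{(K,y)\mid g_y(K)>j\}\subset Q^{k-1}(U)\times U,\qquad S_j=\{(K,y)\mid s_y(K)>j\}\subset Q^k(U)\times U.
\]
Let $j\le c$. Take the fibre over $y\in U$ of the complement of $G_j$ or $S_j$, and stratify it by the length $i$ of $\oK/K$ at $y$. Each stratum is the product of $\{g_y\le j\}$ or $\{s_y\le j\}$ in $P_y^i$ with $Q^{i'}(U\setminus y)$, where $i+i'\ge k-1$. One factor is $(c-1)$-null, by Lemma~\ref{punctual} or by induction. So the complements are $(c-1)$-null, and $G_j$ and $S_j$ are $(c-2)$-null.

Let $\widetilde Q$ be the variety of triples $(K,K^+,y)$ with $K\in Q^k(U)$, $K\subset K^+\subset\oK$ and $K^+/K\simeq\OO_y$. It is the projectivization of a coherent sheaf both over $Q^{k-1}(U)\times U$ and over $Q^k(U)\times U$. By \eqref{proj}, there are two spectral sequences converging to $H^*_{\rm c}(\widetilde Q)$, with terms $E_2^{i,2j}=H^i_{\rm c}(G_j)$ and $E_2^{i,2j}=H^i_{\rm c}(S_j)$, respectively. Since $G_0=Q^{k-1}(U)\times U$, the first shows that $\widetilde Q$ is $c$-null. In the second, the differentials into $E^{i,0}$ vanish for $i\le c$. Hence $S_0$ is $c$-null.

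Finally, $Q^k(U)$ is the topological quotient of $Q^k(U)\times_{\Sym^kU}U^k$ by the symmetric group, and the quotient map factors through $S_0$ by finite maps. Therefore $H^*_{\rm c}(Q^k(U))$ injects into $H^*_{\rm c}(S_0)$.
\end{proof}

\subsection{Quotients with short torsion}

\begin{lemma}\label{sub}
Fix $a$. Let $T$ be a quotient of a sheaf from a bounded family, of dimension $1$ and degree at most $d$, with torsion of length at most $a$. For every integral curve $C$ in its support there is an injection $\OO_C(-m_1)\to T$, with $m_1$ bounded.
\end{lemma}

\begin{proof}
A bounded twist of $T$ has a section which is non-zero at the generic point $\eta$ of $C$. Multiplying it by fewer than $d$ equations of $C$, we arrange that its germ at $\eta$ is non-zero and killed by $I_C$. Let $J$ be the product of the ideals $I_{C'}^d$, for the other curves $C'$ in the support, and of the ideals $\mm_y^a$, for the points $y$ carrying torsion. Multiply further by a section of a bounded twist of $J$ which does not vanish at $\eta$. The resulting section is killed by $I_C$ everywhere and is non-zero at $\eta$.
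\end{proof}

\begin{lemma}\label{curves}
Fix $a\ge2$ and $c$, and let $\chi\gg0$. Let $S\subset Y(W;\gamma,\chi)$ be $a$-local at a set $\Sigma$ of at most $a$ points, and let $z$ be an effective $0$-cycle of degree less than $a$ supported in $\Sigma$. Then the set $S_z$ of those $K\in S$ for which $\oK/K$ has cycle $z$ is $c$-null.
\end{lemma}

\begin{proof}
Write $\gamma=C_1+\dots+C_l$ as a sum of integral curves. Refine the filtration of $W$ by the subsheaves $I_{C_1}\cdots I_{C_i}W$, one generator at a time. We obtain a filtration
\[
W=W_0\supset W_1\supset\dots\supset W_e=I_{C_1}\cdots I_{C_l}W
\]
of bounded length, with terms in a bounded family, in which each $W_{i-1}/W_i$ is a quotient of $\OO_C(-m)$ for a component $C$ of $\gamma$ and a bounded $m$. For $K\in S_z$, put
\[
K_i=(K+W_i)/W_i,\qquad T^i=W_i/(K\cap W_i)\subset W/K.
\]
The sheaf $T^e$ has finite length, less than $a$. So $\chi(K_e)\to-\infty$ as $\chi\to\infty$. We will choose bounded integers $b_0=0,b_1,\dots,b_e$ successively so that the following holds.
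\begin{itemize}
\item[$(*)$] If $\chi(K_{i-1})\ge-b_{i-1}$ and $\chi(K_i)<-b_i$, then $S_z$ meets the $W_i$-cell of $K$ in a $c$-null set.
\end{itemize}
This proves the lemma. Indeed, by Lemma~\ref{level} we may fix $K+W_1$, then $K+W_2$, and so on. We stop at the first $i$ with $\chi(K_i)<-b_i$, and then fix $K\cap W_i$.

Assume the hypotheses of $(*)$, with $b_i$ large. The sheaf $K_{i-1}\subset W/W_{i-1}$ has one of finitely many Hilbert polynomials, so it lies in a bounded family. The kernel of $K_i\to K_{i-1}$ is a subsheaf of $W_{i-1}/W_i$ with very negative Euler characteristic. Hence $W_{i-1}/W_i=\OO_C(-m)$, and its quotient $T^{i-1}/T^i$ has finite and large length.

It follows that $C$ lies in the support of $T^i$. Otherwise it would not lie in the support of $T^{i-1}$. Then $T^{i-1}$ would be killed by the ideal $J$ from the proof of Lemma~\ref{sub}, and the length of $T^{i-1}/T^i$ would be at most that of $\OO_C/J\OO_C$, which is bounded. So Lemma~\ref{sub} provides an injection $\OO_C(-m_1)\to T^i$.

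Next, $I_CK_i$ is the image of a map $I_C\otimes K_{i-1}\to W/W_i$, so it lies in a bounded family. Thus $K_i/I_CK_i$ is an $\OO_C$-module of bounded rank and very negative Euler characteristic. Given $n'$, we can take $b_i$ so large that $H^1((K_i/I_CK_i)(n'))\neq0$. Serre duality then gives a non-zero map $K_i\to\omega_C(-n')$, and $\omega_C$ embeds in a bounded twist of $\OO_C$. So, for any prescribed $n$, we obtain a composition
\[
\varphi_0\colon K_i(n)\longrightarrow\OO_C(-m_1)\longrightarrow T^i
\]
which is non-zero at the generic point of $C$. Let $H\subset\Hom(K_i,T^i)$ consist of the maps $f\varphi_0$, where $f\in H^0(\OO_X(n))$ vanishes to order at least $a$ on $\Sigma$. We take $n$ bounded and such that $\dim H>c$.

It suffices to show that $S_z$ meets each coset of $H$ in the cell in a $c$-null set. We may take the origin $K$ of the coset in $S_z$. By Lemma~\ref{inv}, each $K_{f\varphi_0}$ lies in $S$. The torsion of $W/K_{f\varphi_0}$ at $y\in\Sigma$ has the length prescribed by $z$, because a value $\hom(\OO/\mm_y^a,T)<a$ is necessarily the full length of the torsion of $T$ at $y$. The only remaining condition is that there be no torsion outside $\Sigma$.

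Outside $\Sigma$ the sheaf $T^i$ has no torsion, and outside $C$ nothing changes. So torsion can appear only at the finitely many points $x\in C\setminus\Sigma$ where $W/(K+W_i)$ has torsion. By Lemma~\ref{inv}, its presence at $x$ depends only on the value $f(x)$. This is a closed condition which fails for $f(x)=0$, so it holds for only finitely many values. Hence $S_z$ meets the coset in the complement of finitely many affine hyperplanes. This is a smooth affine variety of dimension greater than $c$, and $(*)$ follows.
\end{proof}

We can now state the main result of this section.

\begin{proposition}\label{key}
Fix $a\ge2$ and $c$. For $\chi\gg0$, the following subsets of $Y(W;\gamma,\chi)$ are $c$-null:
\begin{enumerate}
\item every subset which is $a$-local at a non-empty set $\Sigma$ of at most $a$ points, and on which $g_y\le a$ for all $y\in\Sigma$;
\item the subsets $\{s_y=s\}$ with $y\in X$ and $s\le a$.
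\end{enumerate}
\end{proposition}

\begin{proof}
In case (2), put $\Sigma=\{y\}$. Stratify by the length $k$ of $\oK/K$. Suppose first that $k\ge k_0$, for a large bounded $k_0$. Fix $\oK$, and then the lengths $k_y$ of $\oK/K$ at the points $y\in\Sigma$. We obtain a product $S'\times Q^{k'}(X\setminus\Sigma)$, where $S'\subset\prod_{y\in\Sigma}P_y^{k_y}$ and $k'+\sum k_y=k$. If $k'$ is large, apply Lemma~\ref{floating}. If some $k_y$ is large, fix the other coordinates of $S'$ and apply Lemma~\ref{punctual}.

If $k<k_0$, fix the cycle $z$ of $\oK/K$. Add its support to $\Sigma$, and apply Lemma~\ref{curves} with $a+k_0$ in place of $a$.
\end{proof}

\section{Quotients with a fixed cycle}\label{sec:fib}

Define tautological classes on $Y(V;\gamma,\chi)$ as in the introduction, replacing $-\ch(\mathcal E)$ by the Chern character of the universal quotient. In positive degree they do not change when a constant family is added to the quotient, or when the quotient is replaced by minus the kernel. In this section we prove the following.

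\begin{theorem}\label{fibre}
Fix $c$. For $\chi\gg0$, the map $\Lambda\to H^*(Y(W;\gamma,\chi))$ is an isomorphism in degrees at most $c$. In particular, $Y(W;\gamma,\chi)$ is non-empty and connected.
\end{theorem}

We will remove the components of $\gamma$ one at a time, by adding a summand to $W$.

\begin{lemma}\label{add}
Fix $c$. Let $A=\OO_C(m)$, with $C$ a component of $\gamma$ and $m\gg0$; or let $A=\OO_X^{\rho}$ and $\gamma=0$. For $\chi\gg0$, with a threshold independent of $m$ and $\rho$, the map
\[
Y(W;\gamma,\chi)\longrightarrow Y(W\oplus A;\gamma,\chi),\qquad K\mapsto K\oplus A,
\]
is a $c$-equivalence.
\end{lemma}

\begin{proof}
The map is a closed embedding. As $c$ is arbitrary, it suffices to show that the complement is $c$-null. On the complement, fix $K\cap A$ and put $A'=A/(K\cap A)\ne0$. This level set is the variety of pairs $(K',\varphi)$, where $K'\subset W$ is the projection of $K$ and $\varphi\in\Hom(K',A')$.

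Suppose that $A'$ has finite length. Then $\hom(K',A')\ge\length A'$: translate $A'$ in local coordinates to general points, where $K'$ is free, and use semicontinuity. Stratify the variety of the $K'$ by $h=\hom(K',A')$. Over each stratum we have a vector bundle of rank $h$, so we may assume that $h\le c$. Then $\length A'\le c$, and $g_y(K')\le c$ at every point of the support of $A'$. Such a stratum is $c$-null by Proposition~\ref{key}(1).

Otherwise $A'=\OO_C(m)$. Let $W^{(i)}\subset W$ be the subsheaf of sections lying in $I_C^iW$ at the generic point of $C$. The largest $i$ with $K'\subset W^{(i)}$ is at most $d$. The sheaf $W^{(i)}/W^{(i+1)}$ is a torsion-free $\OO_C$-module from a bounded family, so there is a non-zero map $K'\to\OO_C(m_0)$ with $m_0$ bounded. Hence $\hom(K',A')\ge h^0(\OO_C(m-m_0))>c$.
\end{proof}

\begin{lemma}\label{points}
Theorem~\ref{fibre} holds for $\gamma=0$.
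\end{lemma}

\begin{proof}
Write $k=\chi$ and $\rho=k\rho'$, with $\rho'$ large compared with $k$ and $c$. Both closed embeddings in
\[
Y(W;0,k)\longrightarrow Y(W\oplus\OO^\rho;0,k)\longleftarrow Y(\OO^\rho;0,k)
\]
are $c$-equivalences. For the first this is Lemma~\ref{add}. The complement of the second is a union of $W$-cells of dimension at least $\rho$. So we may replace $W$ by $\OO^\rho$.

Consider the quotients of $\OO^\rho$ of length $i\le k$ supported at $y$. Those killed by $\mm_y$ form a Grassmannian, and the others form a union of $\mm_y\OO^\rho$-cells of dimension at least $\rho-k$. In degrees at most $c+1$, the cohomology of this punctual Quot scheme is therefore the ring of symmetric polynomials in $i$ variables of degree $2$.

Direct sum gives a morphism $(X\times\PP^{\rho'-1})^k\to Y(\OO^\rho;0,k)$ over $\Sym^kX$. By the previous paragraph, in degrees at most $c+1$ it identifies the cohomology of each fibre of the target with the $\mathfrak S_k$-invariant cohomology of the corresponding fibre of the source. By the Leray spectral sequence, pull-back followed by averaging gives an isomorphism
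\[
H^*(Y(\OO^\rho;0,k))\simeq\bigl(H^*(X)[z]^{\otimes k}\bigr)^{\mathfrak S_k}
\]
in degrees at most $c$, where $z$ is the hyperplane class. By Grothendieck--Riemann--Roch, it sends $\tau_{j+3}(\alpha)$ to the power sum $\sum_{i=1}^k\alpha_iz_i^j/j!$. The power sums of positive degree freely generate the invariants in degrees at most $k$, by the usual triangular relation with the monomial symmetric tensors.
\end{proof}

\begin{lemma}\label{remove}
Fix $c$, and let $C$ be a component of $\gamma$. For $m\gg0$ and all $\chi$, the map
\[
Y\bigl(W;\gamma-C,\chi-\chi(\OO_C(-m))\bigr)\longrightarrow Y(W\oplus\OO_C(-m);\gamma,\chi),\qquad K\mapsto K\oplus0,
\]
is a $c$-equivalence.
\end{lemma}

\begin{proof}
The complement of this closed embedding is a union of $W$-cells $\Hom(G,T)$, where $G\subset\OO_C(-m)$ is non-zero and $T$ is a quotient of $W$ with cycle $\gamma$. It suffices to show that $\hom(G,T)>c$. Assume the contrary, and let $F\subset T$ be the torsion.

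At most $c$ points $y\in C$ lie in the support of $F$. At such a point, let $F'$ be the Matlis dual of $F_y$. Then $G_y\otimes F'$ has length at most $c$, so $F'$ has at most $c$ generators. The module $G_y$ is isomorphic to a fractional ideal between $\OO_{C,y}$ and its normalization. Multiplying by a conductor element, it is isomorphic to an ideal containing $\mm_y^e\OO_{C,y}$, with $e$ bounded. Hence $\mm_y^{c+e}$ kills $F'/I_CF'$. Passing to Fitting ideals, we obtain
\[
\mm_y^{c(c+e)}\subset\operatorname{Ann}(F_y)+I_C.
\]
So the product $\mathfrak b$ of the ideals $\mm_y^{c(c+e)}$ kills $\mathcal Ext^1(G,F)$. Since $\mathcal Hom(G,F)$ has finite length, every global section of $\mathfrak b\,\mathcal Hom(G,T/F)$ lifts to $\Hom(G,T)$. Lemma~\ref{sub} gives an injection $\OO_C(-m_1)\to T/F$. Therefore $\hom(G,T)\ge h^0(\mathfrak b\,\OO_C(m-m_1))$, which exceeds $c$ for $m\gg0$.
\end{proof}

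Lemma~\ref{add} needs a positive line bundle on $C$, whereas Lemma~\ref{remove} needs a negative one. We pass from one to the other by elementary modifications.

\begin{proof}[Proof of Theorem~\ref{fibre}]
We use induction on the degree of $\gamma$, starting from Lemma~\ref{points}. All statements about cohomology refer to degrees at most $c$. Choose a component $C$ of $\gamma$, a bounded $m$ for which Lemmas~\ref{add} and~\ref{remove} hold, and a chain
\[
\OO_C(-m)=A_0\subset A_1\subset\dots\subset A_n=\OO_C(m)
\]
with quotients of length $1$. Put $Y_i=Y(W;\gamma,\chi+i)$ and $Y^+=Y(W\oplus A_n;\gamma,\chi+n)$, and define $f_i\colon Y_i\to Y^+$ by $K\mapsto K\oplus A_i$. By Lemma~\ref{add}, $f_n^*$ is an isomorphism.

We claim that if $f_{i+1}^*$ is an isomorphism, then so is $f_i^*$. Let $A_{i+1}/A_i\simeq\OO_y$, and let $Z$ be the variety of pairs $K'\subset K$ with $K\in Y_i$ and $K/K'\simeq\OO_y$. Let $z\in H^2(Z)$ be the class of the line bundle with fibre $K/K'$. The projections $p\colon Z\to Y_i$ and $q\colon Z\to Y_{i+1}$ are projectivizations, with fibres of dimensions $g_y(K)-1$ and $s_y(K')-1$. By Proposition~\ref{key}, for $j\le c$ the open sets $\{g_y\le j\}$ and $\{s_y\le j\}$ are $(c+1)$-null. So \eqref{proj} gives
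\[
H^*(Y_i)[z]\simeq H^*(Z)\simeq H^*(Y_{i+1})[z].
\]
The sheaves lying strictly between $K'\oplus A_i$ and $K\oplus A_{i+1}$ form a $\PP^1$-bundle over $Z$ which maps to $Y^+$. On its two natural sections this map is $f_ip$ and $f_{i+1}q$. The pull-backs along these two sections agree modulo $z$, and the claim follows.

Thus $f_0^*$ is an isomorphism. Since $f_0$ factors through the inclusion of $Y^-=Y(W\oplus A_0;\gamma,\chi)$ in $Y^+$, the map $H^*(Y^+)\to H^*(Y^-)$ is injective. By Lemma~\ref{remove} and induction, the composition $\Lambda\to H^*(Y^+)\to H^*(Y^-)$ is an isomorphism. Hence $\Lambda\simeq H^*(Y^+)\simeq H^*(Y_0)$.
\end{proof}

\section{Asymptotics in the third Chern class}\label{sec:uhl}

Fix $\beta$. The $\mu$-stable reflexive sheaves of rank $r$ and determinant $L$ with $\deg c_2$ bounded above form a bounded family \cite{Mar}. So Theorem~\ref{fibre} applies uniformly to all $(W,\gamma)\in B_\beta$. A subsheaf $K\subset W$ with quotient of dimension at most $1$ is $\mu$-stable, and $\Hom(K,W)=\C$. The classifying morphism is therefore a bijection
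\begin{equation}\label{fib}
Y(W;\gamma,\chi(W)+N)\longrightarrow\pi^{-1}(W,\gamma),
\end{equation}
and it is a homeomorphism because its source is compact. In particular, $\pi$ is surjective for $N\gg0$. We give $B_\beta$ the quotient topology for such an $N$.

Call a sheaf $F$ of rank $r$ and determinant $L$ \emph{admissible} if its torsion subsheaf has finite length and $F^{**}$ is $\mu$-stable. Let $\pi(F)$ be the pair formed by $F^{**}$ and the $1$-cycle of the cokernel of $F\to F^{**}$.

\begin{lemma}\label{top}
The topology of $B_\beta$ is locally compact Hausdorff and independent of $N\gg0$, and $\pi\colon M_{\beta,N}\to B_\beta$ is proper. Every flat family of admissible sheaves with $c_2=\beta$ defines a continuous map to $B_\beta$. The addition maps $\Ch_{\beta'}\times B_\beta\to B_{\beta+\beta'}$ are continuous.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be such a family over a variety $S$, and put
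\[
\Gamma=\{(s,E)\in S\times M_{\beta,N}\mid\pi(\mathcal F_s)=\pi(E)\}.
\]
We claim that $\Gamma$ is Zariski closed and proper over $S$. After stratifying $S$, the double duals form a flat family, and $\Gamma$ is the image of a closed subset of a relative Quot scheme. So $\Gamma$ is constructible. As $M_{\beta,N}$ is separated, it remains to check the existence part of the valuative criterion.

So let $S$ be the spectrum of a discrete valuation ring, with generic point $\eta$ and closed point $0$. Let $\mathcal R=\mathcal F^{**}$ on $X\times S$; its special fibre $\mathcal R_0$ is torsion-free. After extending the ring, we are given $E_\eta\subset\mathcal R_\eta$ whose quotient has the same cycle $\gamma_\eta$ as the cokernel of $\mathcal F_\eta\to\mathcal R_\eta$. Let $\gamma_0$ be the specialization of $\gamma_\eta$, and put $\mathcal E=\mathcal R\cap E_\eta$. Then $\mathcal R/\mathcal E$ is flat, so $\mathcal E_0\subset\mathcal R_0$ has a quotient with cycle $\gamma_0$. The map $\mathcal F_0\to\mathcal R_0$ is an isomorphism in codimension $1$, and its kernel has finite length. So the cokernel of $\mathcal F\to\mathcal R$ is flat away from finitely many points, and its special fibre also has cycle $\gamma_0$. Thus $\mathcal E_0$ is $\mu$-stable and $\pi(\mathcal E_0)=\pi(\mathcal F_0)$, proving the claim.

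Applied to \'etale charts of $M_{\beta,N}$, the claim shows that the equivalence relation defined by $\pi$ is closed and has proper projections. Hence $B_\beta$ is locally compact Hausdorff and $\pi$ is proper. For a general $S$, the map $\Gamma\to S$ is proper and surjective, so $S\to B_\beta$ is continuous. Applying this to the moduli spaces for two values of $N$ gives independence of $N$.

Finally, consider the relative Quot scheme of quotients of the sheaves $E\in M_{\beta,N}$, of dimension at most $1$, class $\beta'$ and Euler characteristic $\chi$. Its map to $\Ch_{\beta'}\times B_\beta$ is proper. It is surjective for large $\chi$, since any cycle of class $\beta'$ is obtained by taking successive kernels of non-zero maps to sheaves $\OO_C(m)$ with $m$ bounded, and $\chi$ can then be increased at will. Passing to kernels lifts the addition map to this Quot scheme, so addition is continuous.
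\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{mt1}]
The universal subsheaf on $Y(W;\gamma,\chi)\times X$ has determinant $L$, so \eqref{fib} respects the tautological classes. These classes define a morphism $\Lambda\otimes\Q_{B_\beta}\to R\pi_*\Q$. By proper base change and Theorem~\ref{fibre}, it is an isomorphism on cohomology sheaves in degrees at most $c+1$ when $N\gg0$. Now take hypercohomology.
\end{proof}

We record a consequence. The spaces $H^i(B_\beta)$ are finite-dimensional. Call a homology class \emph{primitive} if it vanishes on the ideal generated by the elements of $\Lambda$ of positive degree. Then, for $i\le c$ and $N\gg0$,
\begin{equation}\label{prim}
\pi_*\text{ maps the primitive classes in }H_i(M_{\beta,N})\text{ isomorphically onto }H_i(B_\beta).
\end{equation}
For the same reason, this also holds for the map from $\bigcup_{\gamma\in\Ch_{\beta'}}Y(W;\gamma,\chi)$ to $\Ch_{\beta'}$, for fixed $W$ and $\beta'$ and for $\chi\gg0$.

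\section{Asymptotics in the second Chern class}\label{sec:AJ}

\subsection{Lawson homology}

Let $\mathcal Z_1(X)$ be the topological group of algebraic $1$-cycles, the group completion of $\bigsqcup_\beta\Ch_\beta$. By definition, $L_1H_k(X)=\pi_{k-2}\mathcal Z_1(X)$. Addition of cycles makes $\mathsf C=\bigoplus_\beta H_*(\Ch_\beta)$ a ring. We write $\langle\delta\rangle\in\mathsf C$ for the class of the point $\delta$, and $\mathsf C_{\rm loc}$ for the ring obtained by inverting all these classes. We use the following known facts.

\begin{enumerate}
\item[(L1)] We have $\mathsf C_{\rm loc}=H_*(\mathcal Z_1(X))$, and $\pi_0\mathcal Z_1(X)$ is the group of $1$-cycles modulo algebraic equivalence \cite{Law,Fri,LF1}. Each component of $\mathcal Z_1(X)$ is a product of Eilenberg--MacLane spaces, so its rational homology is the graded symmetric algebra on its rational homotopy groups.
\item[(L2)] A semialgebraic $i$-cycle in $\Ch_\beta$ sweeps out an $(i+2)$-cycle in $X$. This gives maps $H_i(\Ch_\beta)\to H_{i+2}(X)$, which for $i>0$ are invariant under translation and induce the cycle map $L_1H_{i+2}(X)\to H_{i+2}(X)$ \cite{FM,LF2}.
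\item[(L3)] If $X$ is a rationally connected threefold, then $\Griff(X)=0$ \cite{BS}, and the cycle map $L_1H_k(X)_\Q\to H_k(X)$ is an isomorphism for all $k\ge3$ \cite{Voi}.
\end{enumerate}

For $\alpha\in H^a(X)$ with $a\ge3$, let $\nu(\alpha)\in H^{a-2}(\Ch_\beta)$ be the image of $\alpha$ under the transpose of the map in (L2). If $\mathcal Z\subset S\times X$ is a flat family of subschemes of dimension at most $1$, then on $S$ we have
\begin{equation}\label{sweep}
\nu(\alpha)=\int_X\ch_2(\OO_{\mathcal Z})\,\alpha .
\end{equation}
Indeed, let $\sigma$ be a semialgebraic $i$-cycle in $S$. The class $\ch_2(\OO_{\mathcal Z})$ has support in $\mathcal Z$, so its cap product with $\sigma\times X$ lies in $H_{i+2}$ of the $(i+2)$-dimensional set $\mathcal Z|_\sigma$. It is thus determined by its multiplicities at general points, and these are the multiplicities of the fibres of $\mathcal Z$.

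\subsection{A homotopy from the Serre construction}

By Lemma~\ref{top}, $\mathsf B=\bigoplus_\beta H_*(B_\beta)$ is a $\mathsf C$-module. For a $\mu$-stable reflexive sheaf $W$, let $\langle W\rangle\in\mathsf B$ be the class of the point $(W,0)$. In this subsection $r\ge2$, and we put $L_m=L(rm)$.

Let $\mathcal P_m\to M_{\beta,N}$ be the space of sheaves $E\in M_{\beta,N}$ equipped with an isomorphism $\det E\simeq L$ and with $r-1$ sections of $E(m)$ which are pointwise independent outside a set of dimension at most $1$.

\begin{lemma}\label{frames}
Given $\beta$, $N$ and $c$, for all large $m$ the map $\mathcal P_m\to M_{\beta,N}$ is a $c$-equivalence, and for each $E$ the space of such sections has the homology of a point in degrees at most $c$.
\end{lemma}

\begin{proof}
For large $m$, the space $\mathcal P_m$ is open in a vector bundle over the $\mu_r$-gerbe. Given $E$, choose $c+2$ disjoint smooth curves in its locally free locus, each cut out by two hyperplanes. For large $m$, uniformly in $E$, the sheaf $E(m)$ is globally generated and its sections surject onto the sections over the union of these curves.

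Sections which are dependent along a divisor are dependent at some point of each curve. On one curve this is a proper closed condition, since a rank drop at a given point has codimension $2$. So the complement of $\mathcal P_m$ has codimension at least $c+2$ in every fibre of the bundle. Removing such a subset does not change the homology in degrees at most $c$, either of the fibres or, by relative Poincar\'e duality, of the total space.
\end{proof}

The cokernel of the $r-1$ sections is free in codimension $1$. It has positive depth at every point of codimension at least $2$, so it is torsion-free. We get an exact sequence
\begin{equation}\label{serre}
0\longrightarrow\OO^{r-1}\longrightarrow\mathcal E(m)\longrightarrow I_{\mathcal Z}\otimes L_m\longrightarrow0
\end{equation}
on $\mathcal P_m\times X$, where $\mathcal Z$ is a flat family of subschemes of dimension at most $1$. Taking cycles and using Lemma~\ref{frames}, we obtain a map
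\[
\zeta_m\colon H_{\le c}(M_{\beta,N})\longrightarrow\mathsf C .
\]

The next lemma provides an extension class whose presence forces stability.

\begin{lemma}\label{force}
For all large $m$ and every $n$, there are a disjoint union $Z_m$ of smooth irreducible curves, each of degree greater than $n$, and a class $\xi_m\in\Ext^1(I_{Z_m}\otimes L_m,\OO^{r-1})$ with the following property. Let
\[
0\longrightarrow\OO^{r-1}\longrightarrow F\longrightarrow I\otimes L_m\longrightarrow0
\]
be an extension, where $I$ is an ideal with $\dim\OO/I\le1$. Assume that at each generic point of $Z_m$ we have $I=I_{Z_m}$ and the extension class is a non-zero scalar multiple of $\xi_m$. Then $F$ is $\mu$-stable. The extension defined by $\xi_m$ itself is reflexive.
\end{lemma}

\begin{proof}
Take $m$ so large that $\deg L_m>0$ and $H^2(L_m^{-1})=0$. Consider the pairs $(V,D)$, where $V$ is a non-zero torsion-free quotient of $\OO^{r-1}$, $D$ is an effective divisor, and $\deg V+\deg D<\deg L_m$. Both degrees are non-negative, so these pairs form a bounded family by Grothendieck's lemma \cite[Lemma~1.7.9]{HL}. By Noetherian induction on this family, there are finitely many distinct points $x_j\in X$ and non-zero vectors $e_j\in\C^{r-1}$ such that, for every pair $(V,D)$, some $j$ satisfies
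\begin{equation}\label{test}
x_j\notin D,\qquad V\text{ is free at }x_j,\qquad e_j\text{ has non-zero image in }V\otimes\OO_{x_j}.
\end{equation}

Choose disjoint smooth complete intersection curves $C_j\ni x_j$ of degree greater than $n$. If their degrees are large enough, the line bundles $\mathcal Ext^1(I_{C_j}\otimes L_m,\OO)=\det N_{C_j}\otimes L_m^{-1}$ have non-zero sections $\omega_j$. Let $Z_m=\bigsqcup C_j$. Since $H^2(L_m^{-1})=0$, there is a class $\xi_m$ whose local part along $C_j$ is $\omega_j\otimes e_j$. The corresponding extension has projective dimension at most $1$ and is locally free outside a finite set, so it is reflexive.

Now let $F$ be as in the statement, and let $G\subset F$ be saturated, of rank less than $r$, with $\mu(G)\ge\mu(F)>0$. Then $G\not\subset\OO^{r-1}$, so the image $G'$ of $G$ in $L_m$ has double dual $L_m(-D)$ for an effective divisor $D$. The sheaf $V=\OO^{r-1}/(G\cap\OO^{r-1})$ is non-zero and torsion-free, and
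\[
\deg L_m-\deg D-\deg V=\deg G>0.
\]
Choose $j$ as in \eqref{test}, and localize at the generic point of $C_j$. The image of the extension class in $\Ext^1(G',V)$ is zero, because $G$ provides a splitting. Here $G'$ has finite colength in $I\otimes L_m$ and $V$ is free of depth $2$, so $\Ext^1(I\otimes L_m,V)\to\Ext^1(G',V)$ is injective. Hence the image of $e_j$ in $V|_{C_j}$ vanishes generically. This contradicts \eqref{test}.
\end{proof}

Let $W_m(m)$ be the extension defined by $\xi_m$. Then $W_m$ is a $\mu$-stable reflexive sheaf of rank $r$ and determinant $L$; in particular, such sheaves exist.

\begin{proposition}\label{homotopy}
Let $m$ be as in Lemmas~\ref{frames} and~\ref{force}, and let $n$ be at least the degree of the fibres of $\mathcal Z$ in \eqref{serre}. For every $x\in H_{\le c}(M_{\beta,N})$, we have
\[
\langle Z_m\rangle\cdot\pi_*x=\zeta_m(x)\cdot\langle W_m\rangle\quad\text{in }\mathsf B.
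\]
\end{proposition}

\begin{proof}
Let $\mathcal J=I_{\mathcal Z}\otimes I_{Z_m}$ on $\mathcal P_m\times X$. The ideal $I_{Z_m}$ has a locally free resolution of length $1$, which stays exact after tensoring with a torsion-free sheaf. So $\mathcal J$ is flat over $\mathcal P_m$. By the choice of $n$, each fibre $Z$ of $\mathcal Z$ meets $Z_m$ in a finite set. Hence the fibres of $\mathcal J$ have torsion of finite length.

Pull back the class $\xi$ of \eqref{serre} and the class $\xi_m$ to $\mathcal J\otimes L_m$. The class $(1-t)\xi+t\xi_m$ defines a flat family of extensions
\[
0\longrightarrow\OO^{r-1}\longrightarrow F_t(m)\longrightarrow\mathcal J\otimes L_m\longrightarrow0
\]
over $\mathcal P_m\times\mathbb A^1$. For $t\ne0$, the quotient of $F_t$ by its torsion is $\mu$-stable by Lemma~\ref{force}.

For $t=0$ there is a map $F_0\to E$, whose kernel has finite length and whose cokernel is a twist of $I_Z\otimes\OO_{Z_m}$. So $F_0$ is admissible too, and $\pi(F_0)$ is obtained from $\pi(E)$ by adding the cycle $Z_m$. In the same way, $\pi(F_1)$ is the pair formed by $W_m$ and the cycle of $Z$. By Lemma~\ref{top}, the family gives a homotopy between these two maps from $\mathcal P_m$ to $B_{\beta+[Z_m]}$.
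\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Main Theorem~\ref{mt2}]
For $r=1$, the map $\Ch_\beta\to B_\beta$ is a homeomorphism, so assume $r\ge2$. We show that multiplication by $\langle W_0\rangle$ is an isomorphism $\mathsf C_{\rm loc}\to\mathsf B_{\rm loc}:=\mathsf C_{\rm loc}\otimes_{\mathsf C}\mathsf B$. Both sides are graded by $H^4(X,\Z)$, and the pieces of degrees $0$ and $\beta_0$ are the two limits in the statement. The explicit formula then follows from (L1).

Given $\beta$, $N$ and $c$, choose $m$ and then $n$ so that Proposition~\ref{homotopy} applies both to $M_{\beta,N}$ and to the moduli space containing $W_0$. The point $W_0$ gives $\langle Z_m\rangle\langle W_0\rangle=\langle Z'\rangle\langle W_m\rangle$, where $Z'$ is the degeneracy cycle of $r-1$ general sections of $W_0(m)$. Therefore
\begin{equation}\label{formula}
\pi_*x=\langle Z'\rangle^{-1}\,\zeta_m(x)\cdot\langle W_0\rangle\quad\text{in }\mathsf B_{\rm loc},\qquad\text{for all }x\in H_{\le c}(M_{\beta,N}).
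\end{equation}
Together with \eqref{prim}, this proves surjectivity.

For injectivity, let $w\in H_c(\Ch_{\beta'})$ be such that $w\langle W_0\rangle$ vanishes in $\mathsf B_{\rm loc}$. After translating $w$, we may assume that $w\langle W_0\rangle=0$ in $H_c(B_\beta)$, where $\beta=\beta_0+\beta'$. For $N\gg0$, consider
\[
Y=\bigcup_{\gamma\in\Ch_{\beta'}}Y(W_0;\gamma,\chi(W_0)+N)\quad\text{and its classifying map}\quad\iota\colon Y\to M_{\beta,N}.
\]
Lift $w$ to a primitive class $\widetilde w\in H_c(Y)$. Then $\iota_*\widetilde w$ is primitive and $\pi_*\iota_*\widetilde w=0$, so $\iota_*\widetilde w=0$ by \eqref{prim}.

On the other hand, let $K\subset W_0$ be a point of $Y$. The cycle attached to $r-1$ sections of $K(m)$ is the sum of the cycle of $W_0/K$ and the degeneracy cycle of the same sections in $W_0(m)$. The second summand factors through the space of sections of $W_0(m)$ from Lemma~\ref{frames}, which has the homology of a point in degrees at most $c$. Hence
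\[
w\cdot\langle Z'\rangle=\zeta_m(\iota_*\widetilde w)=0,
\]
so $w=0$ in $\mathsf C_{\rm loc}$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{mt3}]
(1) We work in degrees at most $c$. By (L1)--(L3), the space $\varinjlim H_*(\Ch_{[\delta]})$ is finite-dimensional, and its dual is the free graded-commutative algebra on the classes $\nu(\alpha)$. Choose $\delta_0$ such that $H_*(\Ch_{[\delta_0]})$ surjects onto this limit. For $\delta\ge\delta_0$ and $\beta=\beta_0+[\delta]$, Main Theorem~\ref{mt2} shows that $H_*(B_\beta)$ surjects onto the limit as well. Dually, $H^*_{\rm per}(B_\beta)$ is freely generated by the classes corresponding to the $\nu(\alpha)$.

It remains to identify their pull-backs to $M_{\beta,N}$. For $r=1$ they are the classes $\tau_2(\alpha)$, by \eqref{sweep}. For $r\ge2$, formula \eqref{formula} shows that they are the classes $\zeta_m^*\nu(\alpha)$. By \eqref{serre}, $\ch_2(\OO_{\mathcal Z})$ and $-\ch_2(\mathcal E)$ differ by a class pulled back from $X$, and $c_1(\mathcal E)$ is pulled back from $X$. So \eqref{sweep} again gives $\zeta_m^*\nu(\alpha)=\tau_2(\alpha)$. Since $\Theta$ is the tensor product of $\Lambda$ with the free algebra on the $\tau_2(\alpha)$, we conclude by Main Theorem~\ref{mt1}.

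(2) If $\alpha\in H^{3,0}(X)$, then $\tau_2(\alpha)$ lies in $F^2H^1(M_{\beta,N},\C)$. This step of the Hodge filtration vanishes for every complex variety \cite{Del}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Projective space}

For $X=\PP^3$, the Poincar\'e series of $\Lambda$ and $\Theta$ are
\begin{align*}
P_\Lambda(t)&=\frac1{(1-t^2)^2(1-t^4)^3}\prod_{i\ge3}\frac1{(1-t^{2i})^4}=1+2t^2+6t^4+14t^6+\cdots,\\
P_\Theta(t)&=\frac1{(1-t^2)^3}\prod_{i\ge2}\frac1{(1-t^{2i})^4}=1+3t^2+10t^4+26t^6+\cdots.
\end{align*}
By Main Theorem~\ref{mt3}, the second series counts the persistent classes in every rank. For $r=1$, Main Theorem~\ref{mt1} says that the Poincar\'e polynomial of the Hilbert scheme of curves of degree $d$ and arithmetic genus $g$ converges, as $g\to-\infty$, to $P_\Lambda(t)$ times that of the Chow variety of curves of degree $d$.

\subsection{Rank two sheaves with $c_1=-1$ and $c_2=1$}

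A stable rank $2$ reflexive sheaf on $\PP^3$ with $c_1=-1$ has $c_2\ge1$. Those with $c_2=1$ are the cokernels of maps $\OO(-2)\to\OO(-1)^{3}$ given by three independent linear forms \cite{Har}; they are the sheaves $S_p(1)$ of \cite[Section~8]{JM}. Hence $B_\beta=\PP^3$, and as $c_3\to-\infty$ the Poincar\'e polynomials of these Gieseker moduli spaces converge to
\[
(1+t^2+t^4+t^6)\,P_\Lambda(t)=1+3t^2+9t^4+23t^6+\cdots.
\]

\subsection{The quintic threefold}

In degree $0$, Main Theorems~\ref{mt1} and~\ref{mt2} say that the connected components of the moduli spaces correspond, in the limit, to the elements of $\Griff(X)$. For a very general quintic, this group has infinite rank \cite{Cle}. So for every $r$ and $L$, the number of connected components of $M_{\beta,N}$, with $N\gg0$, is unbounded as $\beta$ grows.

\end{document}
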